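\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\Ex}{\mathbb{E}}
\newcommand{\NAND}{\mathsf{NAND}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Polynomial Bounds for Approximate Polymorphisms of Predicates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Alekseev and Filmus proved that a $\delta$-approximate generalized polymorphism of a predicate $P \subseteq \{0,1\}^m$ is $\epsilon$-close to an exact one, where $1/\delta$ is of tower type in $1/\epsilon$. We show that $\delta = \epsilon^C$ suffices, where $C$ depends only on $P$ and on the underlying distribution. Moreover, equal functions with equal marginals can be kept equal. This answers two of their open questions.

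The result is sharp in two ways: the exponent has to depend on the distribution, and over an alphabet of size three there is no polynomial bound.

The main tool is an entropy inequality for couplings, which also gives a polynomial form of the Friedgut--Regev removal lemma for Kneser graphs. Over larger alphabets, we prove the qualitative theorem for all predicates without Abelian embeddings.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{sec:introduction}

A Boolean function which passes the linearity test $f(x) \oplus f(y) = f(x \oplus y)$ with probability $1-\epsilon$ is $\epsilon$-close to a linear function~\cite{BLR}. Quantitative versions of Arrow's theorem~\cite{Kalai,Mossel12,Keller}, AND testing~\cite{FLMM}, and the removal lemma for intersecting families~\cite{FR} have the same shape. All of them concern approximate polymorphisms.

\begin{definition}[Generalized polymorphism]
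Let $\Sigma$ be a finite alphabet, let $P \subseteq \Sigma^m$, and let $\mu$ be a distribution on $P$. We view an element of $P^n$ as an $n \times m$ matrix with rows in $P$ and columns $x^{(1)},\dots,x^{(m)}$. Given $f_1,\dots,f_m\colon \Sigma^n \to \Sigma$, write $f(x) = (f_1(x^{(1)}),\dots,f_m(x^{(m)}))$.

The tuple $f$ is a \emph{generalized polymorphism} of $P$ if $f(x) \in P$ for all $x \in P^n$. It is a \emph{$(\mu,\delta)$-approximate generalized polymorphism} if $\Pr_{x \sim \mu^n}[f(x) \notin P] \le \delta$. It is \emph{$\epsilon$-close} to a tuple $g$ if $\Pr[f_j \neq g_j] \le \epsilon$ for every $j$, where the input is drawn from the $n$'th power of the marginal $\mu|_j$.
\end{definition}

Alekseev and Filmus~\cite[Theorem 1.6]{AF} showed that if $\Sigma = \{0,1\}$ and $\mu$ has full support, then for every $\epsilon > 0$ there is $\delta > 0$ such that every $(\mu,\delta)$-approximate generalized polymorphism is $\epsilon$-close to an exact one. Their proof uses a regularity lemma, and gives a bound of tower type. They conjectured that the true dependence is polynomial or even linear. They also asked whether the correction can preserve equalities among the functions, and whether the theorem holds over every alphabet.

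Our main result establishes the polynomial dependence, and preserves equalities.

\begin{theorem}[Main] \label{thm:main}
Let $P \subseteq \{0,1\}^m$ be non-empty, and let $\mu$ be a distribution on $P$ with full support. There is a constant $C = C(P,\mu)$ such that the following holds for all $n \ge 1$ and all $\epsilon \in (0,1/2]$.

Every $(\mu,\epsilon^C)$-approximate generalized polymorphism $f_1,\dots,f_m\colon \{0,1\}^n \to \{0,1\}$ of $P$ is $\epsilon$-close to a generalized polymorphism $g_1,\dots,g_m$ of $P$.

Furthermore, $g_i = g_j$ whenever $f_i = f_j$ and $\mu|_i = \mu|_j$.
\end{theorem}

In particular, if all marginals of $\mu$ coincide, then the property that a single function is a polymorphism of $P$ can be tested with one-sided error using $\mathrm{poly}(1/\epsilon)$ queries.

We describe our other results in Section~\ref{sec:other}, and earlier work in Section~\ref{sec:related}.

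\subsection{Other results} \label{sec:other}

The core of Theorem~\ref{thm:main} is a removal lemma for the predicates $\NAND_r = \{0,1\}^r \setminus \{(1,\dots,1)\}$.

\begin{theorem}[Removal lemma for NAND] \label{thm:nand}
Let $r \ge 2$, and let $\mu$ be a distribution on $\NAND_r$ with full support. There is a constant $C$ such that the following holds for all $n$ and all $\epsilon \in (0,1)$.

If $A_1,\dots,A_r \subseteq \{0,1\}^n$ satisfy $\mu^n(A_1 \times \dots \times A_r) < \epsilon^C$, then we can remove from each $A_j$ a subset of $\mu|_j^n$-measure at most $\epsilon$, so that no $x^{(1)},\dots,x^{(r)}$ from the remaining sets satisfy $x^{(1)} \land \dots \land x^{(r)} = 0$.
\end{theorem}

\paragraph{Intersecting families}
The same method applies directly to Kneser graphs.

\begin{theorem}[Removal lemma for Kneser graphs] \label{thm:kneser}
Let $k \ge 1$, $n \ge 2k+2$, and $\epsilon \in (0,1)$. Let $\mathcal{F}_1,\mathcal{F}_2 \subseteq \binom{[n]}{k}$. Suppose that a uniformly random ordered pair of disjoint $k$-sets belongs to $\mathcal{F}_1 \times \mathcal{F}_2$ with probability less than
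\[
 \epsilon^{9n/(n-2k)}.
\]
Then the two families can be made cross-intersecting by removing at most $\epsilon\binom{n}{k}$ sets from each.
\end{theorem}

Taking $\mathcal{F}_1 = \mathcal{F}_2$ and performing both removals, we make a single family intersecting.

\paragraph{Lower bounds}
The exponent in Theorem~\ref{thm:main} is not bounded by any function of $P$ alone, and the theorem fails over every alphabet with more than two symbols.

\begin{theorem}[Lower bounds] \label{thm:lower}
\leavevmode
\begin{enumerate}[(a)]
\item If $P = \NAND_2$ and $\mu(1,0) = \mu(0,1) = p < 1/2$, then the constant in Theorem~\ref{thm:main} is at least $\frac{2(1-p)}{1-2p}$.
\item There are a predicate $P \subseteq \{0,1,2\}^3$ and a constant $c > 0$ such that the following holds for the uniform distribution $\mu$ on $P$. For every small $\epsilon$, some $(\mu,\epsilon^{c\log(1/\epsilon)})$-approximate generalized polymorphism of $P$ is not $\epsilon$-close to any generalized polymorphism of $P$.
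\end{enumerate}
\end{theorem}

\paragraph{Larger alphabets}
Over larger alphabets, this leaves the qualitative conjecture. We do not settle it in full. Let $\Sigma_j$ be the set of symbols that occur in coordinate $j$ of $P$. An \emph{Abelian embedding} of $P$ consists of maps $\sigma_j$ from $\Sigma_j$ to an Abelian group, not all constant, such that $\sum_j \sigma_j(w_j) = 0$ for all $w \in P$.

\begin{theorem}[Larger alphabets] \label{thm:alphabet}
Let $P \subseteq \Sigma^m$ be a non-empty predicate with no Abelian embedding, and let $\mu$ be a distribution on $P$ with full support. For every $\epsilon > 0$ there is $\delta > 0$ such that, for all $n$, every $(\mu,\delta)$-approximate generalized polymorphism of $P$ is $\epsilon$-close to a generalized polymorphism of $P$.
\end{theorem}

This covers the flexible predicates of~\cite[Theorem 1.10]{AF}. It also covers $\{(a,b,c) \in \mathbb{Z}_3^3 : a+b+c \neq 0\}$, which is singled out in~\cite{AF} as the simplest open case. Indeed, in these predicates any two symbols in a coordinate have a common completion, and so every $\sigma_j$ is constant. Most of the work in Theorem~\ref{thm:alphabet} is done by an inverse theorem of Bhangale, Khot, Liu and Minzer~\cite{BKLM}.

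\subsection{Related work} \label{sec:related}

\paragraph{Approximate polymorphisms}
Chase et al.~\cite{CFMMS} proved the qualitative theorem for truth-functional predicates under the uniform distribution, following the case of AND~\cite{FLMM}. Polynomial bounds were known for particular predicates: parity predicates (linear, for every distribution~\cite{AF}), many truth-functional predicates (see~\cite[Appendix D]{CFMMS}), and the predicates of Arrow's theorem~\cite{Keller,MOS}. Keller's tight bound~\cite{Keller} already shows that the dependence is not always linear. As far as we know, Theorem~\ref{thm:main} is new even for AND and for $\NAND_2$. Filmus~\cite{Filmus} recently applied the theorem of~\cite{AF} to the aggregation of classifications and of equivalence relations.

\paragraph{Removal lemmas}
Friedgut and Regev~\cite{FR} proved removal lemmas for product graphs and for Kneser graphs with $k/n$ fixed. In their result $1/\delta$ is a tower of height $O(\log(1/\epsilon))$. They also approximate the resulting family by an intersecting junta, and this step can be applied after Theorem~\ref{thm:kneser}. Das and Tran~\cite{DT} obtained sharp bounds for families whose size is close to that of a union of stars. Passing to a maximal matching, as we do, is an idea of Fox~\cite{Fox} which is also used in~\cite{FR}. Theorem~\ref{thm:lower}(b) adapts the use of Behrend's sets~\cite{Behrend} by Ruzsa and Szemer\'edi~\cite{RS}.

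\paragraph{Techniques}
The random separating set in Section~\ref{sec:nand} is inspired by the proof of the set-pair inequality of Bollob\'as~\cite{Bollobas}. We combine it with conditionally independent couplings (see~\cite{Szegedy}), a Shearer-type inequality for relative entropy (see~\cite{MT}), and standard tensorization arguments. The entailment graph of Section~\ref{sec:main} comes from judgment aggregation~\cite{NP,DH}, and our extension argument is a form of Davis--Putnam elimination~\cite{DP}. From~\cite{AF} we take the plan of first eliminating parity relations and then rounding subfunctions. Their linearity theorem is the only non-elementary result used to prove Theorem~\ref{thm:main}.

\subsection*{Paper organization}

Section~\ref{sec:outline} outlines the argument, and Section~\ref{sec:tools} collects tools. We prove Theorem~\ref{thm:nand} in Section~\ref{sec:nand}, Theorem~\ref{thm:main} in Section~\ref{sec:main}, Theorem~\ref{thm:kneser} in Section~\ref{sec:kneser}, Theorem~\ref{thm:lower} in Section~\ref{sec:lower}, and Theorem~\ref{thm:alphabet} in Section~\ref{sec:alphabet}. Section~\ref{sec:open} lists open questions.

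\section{Proof outline} \label{sec:outline}

\subsection{NAND predicates}

Suppose that $A_1,A_2 \subseteq \{0,1\}^n$ cannot be made cross-intersecting by removing measure $\epsilon$. Then there is a distribution on disjoint pairs $(X,Y) \in A_1 \times A_2$ whose marginals have relative entropy at most $\log(1/\epsilon)$. Among all such distributions with the same marginals, take the one whose relative entropy $D$ with respect to $\mu^n$ is smallest. Since $\mu^n(A_1 \times A_2) \ge e^{-D}$, it suffices to show that $D = O(\log(1/\epsilon))$.

Choose a random set $R$ which contains $X$ and avoids $Y$, and resample $X$ and $Y$ independently given $R$. By minimality, this cannot decrease the relative entropy. On the other hand, given $X$, the set $R$ retains strictly less than half of the information about $Y$, and vice versa. This gives $D \le 2\log(1/\epsilon) + 2\theta D$ for some $\theta < 1/2$, as required.

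\subsection{General predicates}

A predicate is described by its \emph{clauses}, the minimal partial assignments that it forbids. We call a clause \emph{plain} if the projection of the predicate to its coordinates forbids nothing else.

Clauses can be chained together by resolution. We show that a clause which is not plain, or a cycle of entailments among plain clauses, yields either a parity relation or a constraint linking one function to itself. In the latter case, either one of the functions involved is $\alpha$-close to a constant, or the linked function is very close to a junta on $O(\log(1/\alpha))$ coordinates. Fixing so few coordinates costs only a polynomial factor, and this replaces the regularity lemma.

The remaining functions are subject to an acyclic system of plain clauses. Such a system has only finitely many consequences under resolution, all of them NAND constraints. We apply Theorem~\ref{thm:nand} to each consequence, and then fill in the removed values one at a time. The correction depends only on the function and on its marginal, and so it preserves equalities.

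\section{Entropy and couplings} \label{sec:tools}

Logarithms are natural, $\mu_p$ is the product measure of bias $p$, and $\min(\mu)$ is the smallest positive probability in $\mu$. Given a distribution $\nu$ on a finite product $\Omega_1 \times \dots \times \Omega_r$, we view $\nu^n$ as a distribution on $\Omega_1^n \times \dots \times \Omega_r^n$. A \emph{box} is a product of subsets.

Fix a distribution $\pi$ and a \emph{reference} distribution $\nu$, with $\supp \pi \subseteq \supp \nu$. Suppose that $V$ is computed from a sample by a fixed, possibly randomized, rule. We write $D(V)$ for the relative entropy of the law of $V$ under $\pi$ with respect to its law under $\nu$, and put $D(V \mid U) = D(U,V) - D(U) \ge 0$. We use the chain rule, data processing, Pinsker's inequality, and the bound
\begin{equation} \label{eq:support}
 D(\pi \| \nu) \ge \log \frac{1}{\nu(\supp \pi)}.
\end{equation}
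By convexity,
\begin{equation} \label{eq:conditioning}
 D(V \mid U) \le D(V \mid U,U') \quad \text{if $V$ and $U'$ are independent given $U$ under the reference.}
\end{equation}
In particular, if the reference law of $X = (X_1,\dots,X_n)$ is a product and $F \subseteq [n]$, then
\begin{equation} \label{eq:shearer}
 \sum_{i \in F} D(X_i) \le D(X_F) \le \sum_{i \in F} D(X_i \mid X_{<i}).
\end{equation}

The first lemma is a standard form of reverse hypercontractivity~\cite{MOS}. We include an entropic proof, in the spirit of~\cite{LCCV}.

\begin{lemma}[Hitting lemma] \label{lem:hitting}
If $\nu$ has full support on $\Omega_1 \times \dots \times \Omega_r$, then there is a constant $C$ such that for all $n$ and all $A_j \subseteq \Omega_j^n$,
\[
 \nu^n(A_1 \times \dots \times A_r) \ge \prod_j \nu|_j^n(A_j)^C.
\]
\end{lemma}
\begin{proof}
Any distributions $\alpha_j$ on $\Omega_j$ have a coupling $\beta$ with $D(\beta\|\nu) \le C\sum_j D(\alpha_j \| \nu|_j)$. Indeed, if $t = \sum_j \|\alpha_j - \nu|_j\|_1$ is below a small constant, take $\beta = \nu + \sum_j (\alpha_j - \nu|_j) \otimes \bigotimes_{k \neq j} \nu|_k$, which satisfies $D(\beta\|\nu) = O(t^2)$. Otherwise any coupling satisfies $D(\beta\|\nu) = O(1) = O(t^2)$. In both cases Pinsker's inequality gives the claim.

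Now generate samples from the distributions $\nu|_j^n(\cdot \mid A_j)$ one coordinate at a time, coupling the $r$ conditional laws of the next coordinate as above. By the chain rule, the result has relative entropy at most $C \sum_j \log(1/\nu|_j^n(A_j))$. Apply~\eqref{eq:support}.
\end{proof}

The next lemma allows us to change the distribution while keeping its marginals. A signed measure on $\Omega_1 \times \dots \times \Omega_r$ is \emph{balanced} if all its $r$ marginals vanish.

\begin{lemma}[Transfer lemma] \label{lem:transfer}
Let $\nu,\nu'$ be distributions with $\supp \nu' \subseteq \supp \nu$. Suppose that $\nu - \nu' = \Delta_1 + \dots + \Delta_k$, where $\Delta_s$ is balanced and supported on a box $B_s \subseteq \supp \nu$. Suppose also that each point outside $\supp \nu'$ lies in at most one $B_s$. Then there is a constant $C$ such that $\nu^n(\mathcal{A}) \ge \nu'^n(\mathcal{A})^C$ for all $n$ and all boxes $\mathcal{A} = A_1 \times \dots \times A_r$.
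\end{lemma}
\begin{proof}
First let $\alpha,\beta$ be distributions such that $\beta - \alpha$ is balanced and supported on a box $B$ on which $\beta$ is positive. In a sample from $\alpha^n$ or $\beta^n$, reveal which rows lie in $B$, and the values of all other rows. This information has the same law in both cases. The unrevealed rows are drawn from $\alpha(\cdot \mid B)$ or $\beta(\cdot \mid B)$, and these have the same marginals. If the conditional probability of $\mathcal{A}$ under $\alpha$ is $a$, then each $A_j$ has conditional probability at least $a$. By Lemma~\ref{lem:hitting}, the conditional probability of $\mathcal{A}$ under $\beta$ is at least $a^{C'}$ for a constant $C' \ge 1$. Jensen's inequality gives $\beta^n(\mathcal{A}) \ge \alpha^n(\mathcal{A})^{C'}$.

For the general case, pass from $\nu'$ to $\nu$ by adding $\Delta_1/M,\dots,\Delta_k/M$ in turn, $M$ times over. For large $M$, all intermediate measures are positive on $\supp \nu'$. A point $w \in B_s \setminus \supp \nu'$ is affected only by $\Delta_s$, and $\Delta_s(w) = \nu(w) > 0$. So each step is of the kind considered above.
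\end{proof}

\begin{lemma}[Splitting] \label{lem:splitting}
If the boxes $B_1,\dots,B_k$ share a point $o$, then every balanced measure $\Delta$ on their union is a sum of balanced measures, each supported on a single $B_s$.
\end{lemma}
\begin{proof}
Write $[w]$ for the point mass at $w$, and let $\Delta_w = [w] - \sum_j [o^{j \gets w_j}] + (r-1)[o]$. This measure is balanced, and is supported on every $B_s$ which contains $w$. Since $\Delta$ is balanced, $\Delta = \sum_w \Delta(w)\Delta_w$.
\end{proof}

\begin{lemma}[Matching lemma] \label{lem:matching}
Let $\nu_j$ be a distribution on a finite set $V_j$ for $j \in [r]$, and let $E \subseteq V_1 \times \dots \times V_r$. Either there are subsets of the $V_j$, each of measure at most $\epsilon$, which together meet every tuple in $E$, or there is a distribution on $E$ whose $j$'th marginal is at most $\nu_j/\epsilon$ for all $j$.
\end{lemma}
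\begin{proof}
Among the non-negative measures on $E$ whose marginals are at most $\nu_j$, take one of maximum total mass $t$. The points at which the constraint is tight meet every tuple, and have measure at most $t$ in each $V_j$. If $t > \epsilon$, normalize the measure.
\end{proof}

\section{NAND predicates} \label{sec:nand}

In this section we prove Theorem~\ref{thm:nand}. We start with a strict data processing inequality.

\begin{lemma}[Thinning] \label{lem:thinning}
Let $Y \in \{0,1\}^n$ have reference law $\mu_b$, where $0 < b < 1$. Obtain $Y'$ by zeroing each bit of $Y$ independently with probability $1/2$. Then $D(Y') \le (\frac12 - \frac b8) D(Y)$.
\end{lemma}
\begin{proof}
Let $n = 1$ and $y = \Pr[Y = 1]$. As functions of $y$, both $D(Y)$ and $D(Y')$ vanish at $b$ together with their first derivatives. Their second derivatives at $t$ are $\frac{1}{t(1-t)}$ and $\frac{1}{t(2-t)}$. By Taylor's formula, $D(Y')/D(Y)$ is an average of $\frac{1-t}{2-t} \le \frac12 - \frac t4$ over $t$ between $y$ and $b$, with weight $\frac{|y-t|}{t(1-t)}$. The weighted mean of $t$ is at least $b/2$. This is clear if $y > b$, and if $y < b$ it holds since the weight increases with $t$.

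For general $n$, the chain rule and~\eqref{eq:conditioning} give $D(Y') \le \sum_i D(Y'_i \mid Y_{<i})$. Apply the case $n = 1$ to each term.
\end{proof}

\subsection{Coupling inequality}

\begin{lemma}[Coupling inequality] \label{lem:coupling}
Let $\mu(w) \propto \prod_j \lambda_j^{w_j}$ on $\NAND_r$, where $\lambda_j > 0$. There is a constant $C$ such that the following holds for all $n$, with reference $\mu^n$.

Suppose that the law of $W = (X_1,\dots,X_r)$ minimizes $D(W)$ among all distributions on $\NAND_r^n$ with the same laws of $X_1,\dots,X_r$. Then $D(W) \le C\sum_j D(X_j)$.
\end{lemma}
\begin{proof}
Write $X_{-j}$ for the columns other than $X_j$, and let $U_j = \bigwedge_{k \neq j} X_k$, so that $X_j \land U_j = 0$. Put $\Gamma = \sum_j D(X_j \mid X_{-j})$.

\paragraph{Step 1: using minimality}
Fix $j$, and define $R \in \{0,1\}^n$ as follows. If $X_{j,i} = 1$ then $R_i = 1$. If $U_{j,i} = 1$ then $R_i = 0$. The other bits of $R$ are independent and uniform. Under the reference, $X_j$ and $X_{-j}$ are independent given $R$: the value $R_i = 0$ forces $X_{j,i} = 0$, while given $R_i = 1$, the weight of a row $w$ is proportional to $(1/2)^{1-w_j} \prod_k \lambda_k^{w_k}$ on the box $\{w_{-j} \neq (1,\dots,1)\}$.

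Resample $X_j$ and $X_{-j}$ independently given $R$. The result is supported on $\NAND_r^n$, since $X_j \le R$ and $U_j \land R = 0$ still hold, and each column keeps its law. By minimality and data processing,
\begin{equation} \label{eq:resample}
 D(W) \le D(R) + D(X_j \mid R) + D(X_{-j} \mid R) \le D(X_j,R) + D(X_{-j},R).
\end{equation}
Subtracting $D(X_{-j})$ gives
\[
 D(X_j \mid X_{-j}) \le D(X_j) + D(R \mid X_j) + D(R \mid X_{-j}).
\]
Given $X_j$, only the rows with $X_{j,i} = 0$ matter, and there $R$ is a thinning of the complement of $U_j$. Given $X_{-j}$, only the rows with $U_{j,i} = 0$ matter, and there the complement of $R$ is a thinning of the complement of $X_j$. In both cases the thinned bits are i.i.d.\ under the conditional reference, with a fixed bias in $(0,1)$. By Lemma~\ref{lem:thinning}, there is a constant $\theta < 1/2$ such that
\begin{equation} \label{eq:step1}
 D(X_j \mid X_{-j}) \le D(X_j) + \theta D(U_j \mid X_j) + \theta D(X_j \mid X_{-j}).
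\end{equation}

\paragraph{Step 2: a covering argument}
We claim that
\begin{equation} \label{eq:step2}
 \sum_j D(U_j \mid X_j) \le \Gamma.
\end{equation}
Fix a linear order $\prec$ on $[r]$. For $k \neq j$, let
\[
 F_{jk} = \{ i : X_{j,i} = 0 \text{, and } X_{k',i} = 1 \text{ for all } k' \prec k \text{ with } k' \neq j \},
\]
and let $V_{jk}$ be the restriction of $X_k$ to $F_{jk}$. Reveal $X_j$, and then the $V_{jk}$ in the order $\prec$. The set $F_{jk}$ is known before $V_{jk}$ is revealed, and $U_j$ is known at the end. Everything revealed before $V_{jk}$ is a function of $X_{-k}$. Under the reference, given $X_{-k}$, the bits of $V_{jk}$ are i.i.d.\ with bias $\lambda_k/(1+\lambda_k)$. Hence the chain rule and~\eqref{eq:conditioning} give
\[
 D(U_j \mid X_j) \le \sum_{k \neq j} D(V_{jk} \mid X_{-k}).
\]

Now fix $k$ and condition on a value of $X_{-k}$, so that the reference law of $X_k$ is a product. Let $d_i = D(X_{k,i} \mid X_{k,<i})$, computed for the conditional laws. By~\eqref{eq:shearer}, the conditional relative entropy of $V_{jk}$ is at most $\sum_{i \in F_{jk}} d_i$. Let $Z_i = \{j \neq k : X_{j,i} = 0\}$. Then $i \in F_{jk}$ exactly when $j \in Z_i$ and $k$ precedes all of $Z_i \setminus \{j\}$. For a uniformly random order and $j \in Z_i$, this has probability $1/|Z_i|$. So the expected number of sets $F_{jk}$ which contain $i$ is at most $1$, and
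\[
 \Ex_{\prec} \sum_{j \neq k} D(V_{jk} \mid X_{-k}) \le D(X_k \mid X_{-k}).
\]
Summing over $k$ proves~\eqref{eq:step2}. Together with~\eqref{eq:step1}, this gives $(1-2\theta)\Gamma \le \sum_j D(X_j)$.

\paragraph{Step 3: bounding $D(W)$}
It remains to show that $D(W) = O(\Gamma)$, which holds for every law of $W$. Let $n = 1$, let $h$ be the density of $W$ with respect to $\mu$, and let $E_j$ be conditional expectation given $X_{-j}$ under $\mu$. Then
\[
 D(W) \le \Var_\mu(h) \le O(1) \sum_j \Ex_\mu[(h - E_j h)^2] \le O(1) \sum_j D(X_j \mid X_{-j}).
\]
The second inequality holds since $\NAND_r$ is connected under changes of a single coordinate, so that both quadratic forms vanish only on the constants. The third holds since $t \log t$ is strongly convex on $[0,1/\min(\mu)]$. For general $n$, apply this to each row $W_i$ and use~\eqref{eq:conditioning}:
\[
 D(W) = \sum_i D(W_i \mid W_{<i}) \le O(1) \sum_{i,j} D(X_{j,i} \mid X_{-j,i}, W_{<i}) \le O(1) \sum_{i,j} D(X_{j,i} \mid X_{-j}, X_{j,<i}) = O(\Gamma). \qedhere
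\]
\end{proof}

\subsection{Main result}

\begin{proof}[Proof of Theorem~\ref{thm:nand}]
Let $\mu^*$ be the distribution of maximum entropy on $\NAND_r$ with the same marginals as $\mu$. It has full support because $\mu$ does. By Lagrange multipliers, it has the form required in Lemma~\ref{lem:coupling}. The boxes $\{w_j = 0\}$ cover $\NAND_r$ and share the zero vector. So Lemmas~\ref{lem:transfer} and~\ref{lem:splitting} give $\mu^n(\mathcal{A}) \ge (\mu^*)^n(\mathcal{A})^{O(1)}$ for $\mathcal{A} = A_1 \times \dots \times A_r$. We may therefore assume that $\mu = \mu^*$.

Suppose that the removal is impossible. Lemma~\ref{lem:matching} gives a distribution on $\mathcal{A} \cap \NAND_r^n$ with $D(X_j) \le \log(1/\epsilon)$ for all $j$. Minimize $D(W)$ over the distributions on $\NAND_r^n$ with the same marginals. The minimizer is still supported on $\mathcal{A}$, and it satisfies $D(W) = O(\log(1/\epsilon))$ by Lemma~\ref{lem:coupling}. By~\eqref{eq:support}, $\mu^n(\mathcal{A}) \ge \epsilon^{O(1)}$.
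\end{proof}

\section{Main theorem} \label{sec:main}

In this section we prove Theorem~\ref{thm:main}. A \emph{parity predicate} is a set $\{w \in \{0,1\}^S : \bigoplus_{j \in S} w_j = b\}$ with $S \neq \emptyset$. A function or a subset of $\{0,1\}^n$ is \emph{affine} if it is given by a polynomial of degree at most $1$ over $\mathbb{F}_2$. We use the following result.

\begin{theorem}[{Alekseev--Filmus~\cite[Theorem 1.7]{AF}}] \label{thm:parity}
Let $P$ be a parity predicate with at least three coordinates, and let $\mu$ have full support on $P$. Every $(\mu,\delta)$-approximate generalized polymorphism of $P$ is $O(\delta)$-close to a generalized polymorphism consisting of affine functions.
\end{theorem}

\subsection{Clauses and tests} \label{sec:tests}

Let $P \subseteq \{0,1\}^m$ have no constant coordinate, let $\mu$ have full support on $P$, and let $f$ be a $(\mu,\delta)$-approximate generalized polymorphism of $P$.

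\paragraph{Literals and labels}
A \emph{literal} is a pair $\ell = (j,b) \in [m] \times \{0,1\}$, and its negation is $(j,1-b)$. For $w \in \{0,1\}^m$, let $w[\ell]$ be the indicator of $w_j = b$. For a matrix $x$, we define $x[\ell] \in \{0,1\}^n$ row by row. Let $p_\ell = \Pr_\mu[w_j = b]$, and let $A_\ell \subseteq \{0,1\}^n$ be the set for which
\[
 f_j(x^{(j)}) = b \iff x[\ell] \in A_\ell.
\]
The \emph{label} of $\ell$ is the pair $(p_\ell,A_\ell)$. Different literals may have the same label. We write a label as $L = (p_L,A_L)$, and call $\mu_{p_L}(A_L)$ its \emph{mass}.

Let $\bar z$ be the complement of $z \in \{0,1\}^n$, and let $A^\dagger = \{z : \bar z \notin A\}$. If a literal has label $L$, then its negation has label $\bar L = (1-p_L, A_L^\dagger)$. It is possible that $\bar L = L$.

\paragraph{Clauses}
A \emph{clause} is a minimal partial assignment which does not extend to a point of $P$. We regard it as a set of at least two literals. A partial assignment extends to $P$ if and only if it contains no clause. The clauses of a projection $P|_S$ are the clauses of $P$ whose coordinates lie in $S$.

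For a clause $\{\ell_1,\dots,\ell_r\}$, the set $\{(w[\ell_1],\dots,w[\ell_r]) : w \in P\}$ is contained in $\NAND_r$. By minimality, it contains every vector with exactly one zero. The clause is \emph{plain} if this set equals $\NAND_r$.

The \emph{entailment graph} of $P$ has the labels as vertices. It has an edge $L \to \overline{L'}$ whenever some clause contains two distinct literals with labels $L$ and $L'$. A loop counts as a cycle.

\paragraph{Tests}
A \emph{test} is a distribution $\nu$ on $\{0,1\}^r$ together with labels $L_1,\dots,L_r$, such that position $t$ has bias $p_{L_t}$. Its \emph{value} is $\nu^n(A_{L_1} \times \dots \times A_{L_r})$. It is \emph{plain} if $r \ge 2$ and $\supp \nu = \NAND_r$. Literals $\ell_1,\dots,\ell_r$ define a test, namely the law of $(w[\ell_1],\dots,w[\ell_r])$ for $w \sim \mu$. Its value is the probability that $f(x)$ satisfies all these literals. In particular, the test of a clause has value at most $\delta$.

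Suppose that one test has a position labeled $L$, and another has a position labeled $\bar L$. To \emph{resolve} them, we couple the two distributions so that these two bits are complementary and the two samples are independent given them. We then delete the two positions. Resolution has the following properties.
\begin{enumerate}[(R1)]
\item The value of the result is at most the sum of the two values. Indeed, every $z$ satisfies $z \in A_L$ or $\bar z \in A_{\bar L}$.
\item Suppose that we resolve position $c$ of a test with a plain test. Then the bit $z_c$ is replaced by a \emph{block} of new bits. Let $t_c$ be their conjunction. A point is in the new support if and only if some choice of $z_c \ge t_c$ gives a point of the old support.
\item In particular, resolving two plain tests gives a plain test.
\end{enumerate}

\subsection{Junta lemma} \label{sec:junta}

Let $\nu$ be a distribution of triples $(x,y,x') \in \{0,1\} \times Y \times \{0,1\}$, where $Y$ is finite, and let $R_y = \{(x,x') : \nu(x,y,x') > 0\}$. We call $\nu$ \emph{pinning} if:
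\begin{itemize}
\item the bits $x$ and $x'$ have the same bias $p$;
\item every $R_y$ contains one of the perfect matchings $\{00,11\}$ and $\{01,10\}$, or equivalently, projects onto $\{0,1\}$ in both coordinates;
\item $R_{y^*} = \{0,1\}^2$ for some $y^* \in Y$.
\end{itemize}

\begin{lemma}[Junta lemma] \label{lem:junta}
For every pinning distribution $\nu$ there is a constant $C$ such that the following holds. Let $A \subseteq \{0,1\}^n$ and $E \subseteq Y^n$ satisfy
\[
 \Pr_{\nu^n}[y \in E] \ge \alpha, \qquad \Pr_{\nu^n}[x \in A,\ y \in E,\ x' \notin A] \le \delta.
\]
Then $A$ is $C\delta^{1/C}\alpha^{-2}$-close, under $\mu_p$, to a junta on at most $C\log(1/\alpha)$ coordinates.
\end{lemma}
\begin{proof}
Chain two copies of $\nu$ as $(x,y_1,x')$ and $(x',y_2,x'')$, independently given $x'$. Let $\nu_2$ be the law of $(x,y_1,y_2,x'')$. The box $\mathcal{A} = A \times E \times E \times A^c$ satisfies $\nu_2^n(\mathcal{A}) \le 2\delta$. The support of $\nu_2$ contains the full boxes $B_1 = \{y_1 = y^*\}$ and $B_2 = \{y_2 = y^*\}$. It also contains all points $(x,y,y,x)$, since the square of either matching is the identity.

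We define a second distribution $\nu'$ with the same four marginals. Let $\nu_Y$ be the law of $y$, and sample $(y_1,y_2)$ according to the matrix
\[
 M = \operatorname{diag}(\nu_Y) - \kappa \sum_{y \neq y^*} (e_y - e_{y^*})(e_y - e_{y^*})^T,
\]
where $\kappa > 0$ is small enough that $M$ is positive semidefinite with positive diagonal. Sample $x$ independently, with bias $p$. If $y^* \in \{y_1,y_2\}$, sample $x''$ independently with bias $p$. Otherwise set $x'' = x$. Then $B_1 \cup B_2 \subseteq \supp \nu' \subseteq \supp \nu_2$.

For each $w = (x,y_1,y_2,x'') \in \supp \nu_2 \setminus (B_1 \cup B_2)$, consider the box $B_w = \{x\} \times \{y_1,y^*\} \times \{y_2,y^*\} \times \{x''\}$. Its three other points lie in $B_1 \cup B_2$, and the alternating sum of its four points is balanced. Subtracting suitable multiples of these alternating sums from $\nu_2 - \nu'$ leaves a balanced measure on $B_1 \cup B_2$, to which Lemma~\ref{lem:splitting} applies. Hence Lemma~\ref{lem:transfer} gives $\nu'^n(\mathcal{A}) \le (2\delta)^{\Omega(1)}$.

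We now bound $\nu'^n(\mathcal{A})$ from below. Let $\mathcal{E}$ be the event $y_1,y_2 \in E$. The Cauchy--Schwarz inequality for the form $M^{\otimes n}$ gives $\Pr[\mathcal{E}] \ge \alpha^2$. Let $T$ be the set of rows in which $y_1$ or $y_2$ equals $y^*$, and let $q > 0$ be the probability that a given row is in $T$. Define
\[
 J = \{ i : \Pr[i \in T \mid \mathcal{E}] < q/2 \}.
\]
Conditioning on $\mathcal{E}$ gives a law of relative entropy at most $2\log(1/\alpha)$. By~\eqref{eq:shearer} and Pinsker's inequality, $|J| = O(\log(1/\alpha))$.

Given $y_1,y_2$, the vector $x$ has law $\mu_p$, and $x''$ is obtained from it by resampling the coordinates in $T$. So in terms of the $p$-biased Fourier expansion,
\[
 \nu'^n(\mathcal{A}) = \Pr[\mathcal{E}] \cdot \Ex\Bigl[\sum_{S \cap T \neq \emptyset} \widehat{1_A}(S)^2 \Bigm| \mathcal{E}\Bigr] \ge \frac{q\alpha^2}{2} \sum_{S \not\subseteq J} \widehat{1_A}(S)^2.
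\]
Rounding $\Ex[1_A \mid x_J]$ gives a $J$-junta whose distance from $A$ is at most twice the last sum.
\end{proof}

A test \emph{pins} the label $L$ if it has two positions labeled $L$ and $\bar L$ with the following property. Write their bits as $x$ and $1-x'$, and the remaining $k \ge 1$ bits as $y$. Then the law of $(x,y,x')$ is pinning, with $Y = \{0,1\}^k$.

\begin{lemma}[Finding a pinning test] \label{lem:pinning}
Suppose that no projection of $P$ is a parity predicate. If some clause is not plain, or if the entailment graph has a cycle, then some label is pinned by a test obtained from $O_m(1)$ clauses by resolution.
\end{lemma}
\begin{proof}
Suppose first that all clauses are plain, and let $L_0 \to L_1 \to \dots \to L_k = L_0$ be a simple cycle. The $t$'th edge comes from a clause with labels $L_{t-1}$ and $\bar L_t$. If this clause has size two then $p_{L_{t-1}} < p_{L_t}$, and so some clause on the cycle is longer. Resolving along $L_1,\dots,L_{k-1}$ gives a plain test with positions labeled $L_0$ and $\bar L_0$, and at least one more position. Here $R_y$ is the relation $x \le x'$ if $y$ is all ones, and is full otherwise. So the test pins $L_0$.

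Now take a smallest clause which is not plain, and let $S$ be its set of coordinates. Negate coordinates so that the clause is the all-ones assignment, and let $Q = P|_S$. Since $Q$ contains all vectors with exactly one zero, every other clause of $Q$ has at least two zeros. There is such a clause, since the all-ones clause is not plain. Also $|S| \ge 3$, since otherwise $Q$ is a parity predicate. Call a clause of $Q$ \emph{proper} if it does not use all of $S$. Proper clauses are plain.

\paragraph{Case 1: there is a proper clause $u$}
Let $a,b$ be two zeros of $u$. Let $N \subseteq S$ consist of the coordinates which are zero in some proper clause. Start with the test of the all-ones clause. Resolve each position $c \in N \setminus \{a\}$ with a proper clause which is zero at $c$, using $u$ for $c = b$. Let $x = z_a$. The block of $b$ has a position whose label is the negation of the label of $a$, and we call its bit $1-x'$. Let $y$ be the remaining bits. By (R2), $(x,x') \in R_y$ if and only if some $z \in Q$ has $z_a = x$, agrees with $y$ outside $N$, and satisfies $z_c \ge t_c$ for all $c \in N \setminus \{a\}$.

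Fix $y$. Given $x$, take $x' = 1$, so that $t_b = 0$, and set $z_c = 1$ for $c \in N \setminus \{a,b\}$. This specifies $z$ on $S \setminus \{b\}$. A clause avoiding $b$ has two zeros in $N \setminus \{b\}$, and so it has one in $N \setminus \{a,b\}$. Hence the partial assignment contains no clause, and extends to $Q$. Similarly, given $x'$, set $z_c = 1$ for all $c \in N \setminus \{a\}$. This assignment on $S \setminus \{a\}$ contains no clause, and so it extends to $Q$. Thus $R_y$ projects onto both coordinates.

It remains to find $y^*$. If $u$ has at least three literals, set a third one to $0$ in the block of $b$. Then $t_b = 0$ regardless of $x'$, and $R_y$ is full by the previous paragraph. Otherwise, $u$ states that $z_a = 0$ implies $z_b = 1$, and so $00,01 \in R_y$ for all $y$. Let $z \in Q$ have a single zero, located outside $\{a,b\}$. Any $y$ which is compatible with $z$ also satisfies $10,11 \in R_y$.

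\paragraph{Case 2: there is no proper clause}
Then no two points outside $Q$ are adjacent in the cube. Take a second clause, and let $a,b$ be two of its zeros. Resolve it with the all-ones clause at $b$. The two positions coming from $a$ have opposite labels, and provide $x$ and $1-x'$.

For $s \in \{0,1\}^{S \setminus \{a,b\}}$, let $Q_s = \{(z_a,z_b) : (z_a,z_b,s) \in Q\}$. Each $Q_s$ contains a perfect matching. The remaining bits $y$ encode a pair $(s,s')$, and
\[
 R_y = \{(x,x') : (x,z_b) \in Q_s \text{ and } (x',z_b) \in Q_{s'} \text{ for some } z_b\}.
\]
So $R_y$ contains a perfect matching. If $|Q_s| \ge 3$ for some $s$, then $R_y$ is full when $s' = s$, and we are done. Otherwise every $Q_s$ is a perfect matching. Since no two points outside $Q$ are adjacent, flipping any bit of $s$ switches the matching. Then $Q$ is a parity predicate, contrary to assumption.
\end{proof}

\subsection{Plain predicates} \label{sec:plain}

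We need two facts about predicates all of whose clauses are plain.

\begin{lemma}[Counting lemma] \label{lem:counting}
Suppose that all clauses of $P$ are plain. There is a constant $C \ge 1$ such that the following holds for every $(\mu,\delta)$-approximate generalized polymorphism $f$ and every $\theta \in (0,1/2]$. If $w \in P$ and $\Pr[f_j = w_j] \ge \theta$ for all $j$, then $\Pr[f(x) = w] \ge \theta^C - C\delta$.
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m = 0$ being trivial. Let $C'$ work for all proper projections of $P$. If $\Pr[f_j \neq w_j] \le \theta^{C'}/2$ for some $j$, then omitting coordinate $j$ gives $\Pr[f(x) = w] \ge \theta^{C'}/2 - C'\delta$. So we may assume that all labels have mass at least $\theta^{C'}/2$.

Let $N$ be the set of $j$ such that $(j,1-w_j)$ belongs to a clause. Start with the test of the literals $(j,w_j)$, and resolve each position $j \in N$ with such a clause. Every clause disagrees with $w$ at some coordinate, and this coordinate is in $N$. Hence every assignment which agrees with $w$ on $N$ lies in $P$. By (R2), the resulting test has full support, and so by Lemma~\ref{lem:hitting} its value is at least $\theta^{O(1)}$. By (R1), its value is at most $\Pr[f(x) = w] + m\delta$.
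\end{proof}

A \emph{derived test} is a test obtained from the clauses by any number of resolutions, possibly none. A family of sets $H_L \subseteq \{0,1\}^n$, indexed by the labels, is \emph{consistent} if:
\begin{enumerate}[(C1)]
\item there are no $L,z$ such that $z \in H_L$ and $\bar z \in H_{\bar L}$;
\item no derived test, with labels $L_1,\dots,L_r$, has vectors $z^{(t)} \in H_{L_t}$ satisfying $\bigwedge_t z^{(t)} = 0$.
\end{enumerate}

\begin{lemma}[Extension lemma] \label{lem:extension}
Suppose that all clauses are plain and that the entailment graph is acyclic.
\begin{enumerate}[(a)]
\item There are $O_m(1)$ derived tests. Each is plain, and is obtained from $O_m(1)$ clauses.
\item If two distinct positions of a derived test have labels $L$ and $L'$, then the graph has a path of positive length from $L$ to $\overline{L'}$.
\item Every consistent family $(H_L)$ is contained in a consistent family $(G_L)$ with $G_{\bar L} = G_L^\dagger$ for all $L$.
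\end{enumerate}
\end{lemma}
\begin{proof}
A derived test is described by a tree, whose nodes are copies of clauses and whose edges are resolved pairs of positions. A path in the tree gives a walk in the entailment graph: entering a node at a position labeled $L$ and leaving it at a position labeled $L'$ gives the edge $L \to \overline{L'}$, and we then enter the next node at a position labeled $\overline{L'}$. This proves~(b). It also shows that the tree has diameter $O(m)$. Its degrees are at most $m$, and so~(a) follows, using (R3).

For~(c), let $(G_L)$ be a maximal consistent family containing $(H_L)$. Suppose that $z \notin G_L$ and $\bar z \notin G_{\bar L}$. Adding $z$ to $G_L$ preserves (C1), and so it violates (C2) for some test $T_1$. Likewise, adding $\bar z$ to $G_{\bar L}$ violates (C2) for some test $T_2$.

If both violations used the new element at least twice, then~(b) would give paths from $L$ to $\bar L$ and back. So without loss of generality, the violation of $T_2$ uses it exactly once. Let $u_1,u_2$ be the conjunctions of the old elements in the two violations. Then $u_1 \land z = 0$ and $u_2 \land \bar z = 0$, and so $u_1 \land u_2 = 0$. Resolve each position of $T_1$ which uses the new element with a separate copy of $T_2$. The resulting derived test violates (C2) using old elements only, a contradiction.
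\end{proof}

\subsection{Concluding the proof} \label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be a $(\mu,\delta)$-approximate generalized polymorphism, where $\delta > 0$ is smaller than a suitable constant. It suffices to find $g$ at distance $\delta^{\Omega(1)}$. If coordinate $j$ of $P$ is constantly $b$, then $f_j(b,\dots,b) = b$, and we set $g_j = f_j$ and delete the coordinate. So we may assume that no coordinate is constant.

Implicit constants depend only on $P$ and $\mu$. The tests considered below also depend on a subset of $[m]$, and on which literals share a label. There are only finitely many possibilities for these data.

\paragraph{Parity relations}
Call two literals \emph{linked} if $w[\ell] = w[\ell']$ for all $w \in P$, or if they are $(i,b)$ and $(j,b)$ with $f_i = f_j$ and $\mu|_i = \mu|_j$. Linked literals have the same bias, their sets are $\delta$-close, and their negations are linked. In each connected component of this relation, we replace all sets by a single set $A$ at distance $O(\delta)$, and we use $A^\dagger$ in the negated component. The set $A$ is chosen as follows.
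\begin{itemize}
\item Suppose that the component involves a coordinate of a parity projection $P|_S$ with $|S| \ge 3$. Then we use the affine set given by Theorem~\ref{thm:parity}. It is the only affine set at distance $O(\delta)$, since distinct affine sets are at distance at least $\min(\mu)$. So the choice is unambiguous, and commutes with $\dagger$.
\item Otherwise we use the set of any member. If the component is its own negation, then the bias is $1/2$, and this set is $O(\delta)$-close to its dual. In that case we redefine it on $\{z_1 = 0\}$ so that $A = A^\dagger$.
\end{itemize}
From now on, $f$ and the labels refer to the modified sets. The error of $f$ is $O(\delta)$.

We will construct a set $G_L$ for each label, with $G_{\bar L} = G_L^\dagger$, and with $G_L = A_L$ whenever $A_L$ is affine. These sets define $g_1,\dots,g_m$. Since linked literals have the same label, the ``furthermore'' clause holds, and $g$ satisfies all parity projections of size two. Since affine sets are unchanged, $g$ also satisfies all larger parity projections.

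Starting from $B = [m]$, as long as some $S \subseteq B$ gives a parity predicate $P|_S$, delete one element of $S$ from $B$. At the end, no projection of $P|_B$ is a parity predicate. The deleted coordinates are determined by parity relations which $g$ satisfies. So it will suffice to show that $g(x)|_B \in P|_B$ for all $x \in P^n$.

\paragraph{Constructing the junta}
Let $c > 0$ be a small constant, chosen after the other constants in this step and the next. One of the $m+1$ intervals $[\delta^{c^t},\delta^{c^{t+1}})$, for $0 \le t \le m$, contains none of the numbers $\min_b \Pr[f_j = b]$. Denote it by $[\eta,\alpha)$. Thus $\delta \le \eta \le \delta^{c^m}$ and $\alpha = \eta^c$.

For constants $\kappa \in (0,1]$ and $K$, let $Z$ consist of the labels whose set is $\eta^\kappa$-close to a junta on at most $K\log(1/\alpha)$ coordinates. It is closed under negation, and every label outside $Z$ has mass at least $\alpha$. Let $I$ consist of the coordinates in $B$ whose labels are not in $Z$. We can choose $\kappa$ and $K$ so that the following hold for all small $c$.
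\begin{enumerate}[(a)]
\item All clauses of $P|_I$ are plain, and its entailment graph is acyclic.
\item No label whose set is affine occurs in a clause of $P|_I$.
\end{enumerate}

If~(a) fails, then Lemma~\ref{lem:pinning} gives a test of value $O(\eta)$ which pins a label $L$, and all of its labels are outside $Z$. Let $E$ be the product of the sets at the positions forming $y$. By Lemma~\ref{lem:hitting}, $E$ has measure at least $\alpha^{O(1)}$. By Lemma~\ref{lem:junta}, $A_L$ is $O(\eta^{\Omega(1)}\alpha^{-O(1)})$-close to a junta on $O(\log(1/\alpha))$ coordinates. For suitable $\kappa,K$ and small $c$, this means that $L \in Z$, a contradiction.

For~(b), suppose that $1_{A_L} = (1 \pm \chi_T)/2$, where $\chi_T(z) = \prod_{i \in T} (-1)^{z_i}$, and that $L$ occurs in a clause of $P|_I$. Let $F$ be the indicator that the other literals of the clause are satisfied. By Lemma~\ref{lem:hitting}, $\Ex F \ge \alpha^{O(1)}$. The clause is plain, and so the bit labeled $L$ is not determined by the other bits. Hence the conditional expectation of $\chi_T$ given the other columns has $L^2$ norm $\rho^{|T|}$, for a constant $\rho < 1$. The value of the clause is therefore at least $(\Ex F - \rho^{|T|})/2$. Since this value is $O(\eta)$, for small $c$ we get $|T| = O(\log(1/\alpha))$. So $L \in Z$, again a contradiction.

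\paragraph{Conditioning on the junta}
For each label in $Z$, choose a junta as in the definition of $Z$, and let $J$ be the union of their sets of coordinates. Then $|J| = O(\log(1/\alpha))$. Under $\mu^n$, and under each derived test of $P|_I$, every possible value of the rows in $J$ has probability at least $\alpha^{O(1)} = \eta^{O(c)}$.

So for small $c$, each $L \in Z$ has a unique $J$-junta $G_L$ within distance $\eta^\kappa$ of $A_L$. By uniqueness, $G_{\bar L} = G_L^\dagger$. An affine set is either a $J$-junta or at distance at least $\min(\mu)$ from all $J$-juntas, and so $G_L = A_L$ if $A_L$ is affine.

Let $f'$ be obtained from $f$ by replacing $A_L$ with $G_L$ for all $L \in Z$. Put $\delta' = \eta^{\kappa/2}$. For small $c$, which we now fix, we have:
\begin{enumerate}[(i)]
\item conditioned on any value of the rows in $J$, the probability that $f'(x) \notin P$ is at most $\delta'$;
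\item conditioned on any possible value of the rows in $J$, each derived test of $P|_I$ has value at most $\delta'$.
\end{enumerate}

\paragraph{Rounding}
It remains to define $G_L$ for $L \notin Z$. We use the entailment graph and the derived tests of $P|_I$. A label outside $Z$ which does not occur in $P|_I$ is treated as an isolated vertex.

Each derived test is plain and has value $O(\eta)$. Apply Theorem~\ref{thm:nand} to each of them, and remove from $A_L$ everything that is removed at any position labeled $L$. We obtain sets $A'_L \subseteq A_L$ which satisfy (C2), such that $A_L \setminus A'_L$ has measure at most $\eta^{\Omega(1)}$.

Let $\rank(L) < 2m$ be the length of the longest path starting at $L$. For a large constant $M$, define
\[
 \theta_L = (\delta')^{M^{\rank(L)-2m}}.
\]
Then $(\delta')^{1/M} \le \theta_L \le (\delta')^{M^{-2m}}$, and if there is a path of positive length from $L$ to $L'$ then $\theta_{L'} \ge \theta_L^{1/M}$. As $\delta$ is small, all $\theta_L$ are smaller than $\min(\mu)/4$.

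Let $a_L(z)$ be the $\mu_{p_L}$-measure of $A_L$ conditioned on agreeing with $z$ on $J$. Thus $a_{\bar L}(\bar z) = 1 - a_L(z)$. Define
\[
 H_L = \{z : a_L(z) > 1-\theta_L\} \cup \{z \in A'_L : a_L(z) \ge \theta_{\bar L}\}.
\]
Every $z \in H_L$ satisfies $a_L(z) \ge \theta_{\bar L}$.

We claim that $(H_L)$ is consistent. Suppose that $z \in H_L$ and $\bar z \in H_{\bar L}$. Then $\theta_{\bar L} \le a_L(z) \le 1 - \theta_L$. So $z \in A'_L$ and $\bar z \in A'_{\bar L}$, which is impossible. This proves (C1).

Now suppose that vectors $z^{(t)} \in H_{L_t}$ violate (C2) for some derived test. They cannot all lie in the sets $A'_{L_t}$, so we may assume that $a_{L_1}(z^{(1)}) > 1-\theta_{L_1}$. For $t \ge 2$, Lemma~\ref{lem:extension}(b) gives $a_{L_t}(z^{(t)}) \ge \theta_{\bar L_t} \ge \theta_{L_1}^{1/M}$. Condition the test on agreeing with the vectors $z^{(t)}$ on $J$. The positions $t \ge 2$ jointly have full support. So by Lemma~\ref{lem:hitting}, for large $M$ the conditional value is at least
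\[
 \theta_{L_1}^{O(1/M)} - \theta_{L_1} \ge \theta_{L_1}^{1/2} - \theta_{L_1} \ge \theta_{L_1} > \delta'.
\]
This contradicts~(ii), and proves (C2).

Let $(G_L)$ be the extension of $(H_L)$ given by Lemma~\ref{lem:extension}(c). If $z \in A_L \triangle G_L$ then $z \in A_L \setminus H_L$ or $\bar z \in A_{\bar L} \setminus H_{\bar L}$. So $A_L \triangle G_L$ has measure at most $\eta^{\Omega(1)} + \theta_L + \theta_{\bar L} = \delta^{\Omega(1)}$, as required.

If $A_L$ is affine, then $A'_L = A_L$ by~(b). Moreover, $a_L$ either equals $1_{A_L}$ or takes all its values in $[\min(\mu),1-\min(\mu)]$. In both cases $H_L = A_L$. The same holds for $\bar L$, and so $G_L = A_L$.

\paragraph{Verification}
Suppose that for some $x \in P^n$, the output $w = g(x)$ contains a clause of $P|_B$, with set of coordinates $S$. If $S \subseteq I$, then the vectors $x[\ell]$, for $\ell$ in the clause, contradict (C2) for $(G_L)$. So $S' = S \cap I$ is a proper subset of $S$, and hence $w|_{S'} \in P|_{S'}$.

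Condition on the rows in $J$ being as in $x$. For $j \in S \setminus I$, the function $f'_j = g_j$ becomes the constant $w_j$. For $j \in S'$, let $L$ be the label of $(j,w_j)$, and let $z = x[(j,w_j)]$. Since $z \in G_L$, we have $\bar z \notin H_{\bar L}$. So the conditional probability that $f'_j = w_j$ is $a_L(z) \ge \theta_{\bar L} \ge (\delta')^{1/M}$.

By~(i), the subfunctions indexed by $S'$ form a $(\mu|_{S'},\delta')$-approximate generalized polymorphism of $P|_{S'}$, and all clauses of this predicate are plain. By Lemma~\ref{lem:counting}, these subfunctions evaluate to $w|_{S'}$ with probability at least $(\delta')^{O(1/M)} - O(\delta')$. For large $M$ this exceeds $\delta'$. Whenever they do so, the output of $f'$ contains the clause, which contradicts~(i).
\end{proof}

\section{Intersecting families} \label{sec:kneser}

In this section we prove Theorem~\ref{thm:kneser}. The following lemma replaces Lemma~\ref{lem:thinning}.

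\begin{lemma}[Thinning on the slice] \label{lem:slice}
Let $Z$ be a random $a$-subset of $[N]$, with the uniform distribution as reference. Let $Z_s$ be a uniformly random $s$-subset of $Z$. Then $D(Z_s) \le \theta(s) D(Z)$, where
\[
 \theta(s) = \frac{\omega_1 + \dots + \omega_s}{\omega_1 + \dots + \omega_a}, \qquad \omega_t = \frac{1}{N-t+1}.
\]
\end{lemma}
\begin{proof}
List the elements of $Z$ in random order $z_1,\dots,z_a$, and let $d_t = D(z_t \mid z_{<t})$. Then $D(Z_s) = d_1 + \dots + d_s$. It suffices to show that $d_t/\omega_t$ is non-decreasing.

Let $t < a$, and condition on $z_{<t}$. The elements $z_t$ and $z_{t+1}$ are distinct, and they have the same law $q$ on the $N' = N-t+1$ remaining points. By~\eqref{eq:support}, their mutual information is at least $-\log(1-\|q\|_2^2)$. Hence the conditional versions of $d_t$ and $d_{t+1}$ satisfy
\[
 d_{t+1} - d_t = \log\frac{N'-1}{N'} + I(z_t;z_{t+1}) \ge \log \frac{1-1/N'}{1-\|q\|_2^2} \ge \frac{N'\|q\|_2^2-1}{N'-1} \ge \frac{d_t}{N'-1}.
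\]
Here we used $\log u \ge 1-1/u$, and the fact that relative entropy is at most $\chi^2$ divergence. Averaging over $z_{<t}$ gives $(N'-1)d_{t+1} \ge N'd_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kneser}]
The reference is the uniform distribution on disjoint pairs $W = (X,Y)$. Suppose that the removal is impossible. Lemma~\ref{lem:matching} gives a distribution on disjoint pairs in $\mathcal{F}_1 \times \mathcal{F}_2$ with $D(X),D(Y) \le \log(1/\epsilon)$. Among the distributions on disjoint pairs with these marginals, choose one which minimizes $D(W)$.

Let $N = n-k$, $a = n-2k$, $s = \lfloor a/2 \rfloor$, and $s' = a-s$. Let $R$ be the union of $X$ and a random $s$-subset of $Z = [n] \setminus (X \cup Y)$. Under the reference, $X$ and $Y$ are independent given $R$. As in~\eqref{eq:resample}, minimality gives
\[
 D(W) \le D(X) + D(Y) + D(R \mid X) + D(R \mid Y).
\]
Given $X$, the set $R$ is equivalent to a random $s$-subset of $Z$. Given $Y$, it is equivalent to a random $s'$-subset of $Z$. By Lemma~\ref{lem:slice},
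\[
 D(W) \le 2\log(1/\epsilon) + (\theta(s) + \theta(s')) D(W).
\]
Since $\omega_{t+s'} - \omega_t = s'\omega_t\omega_{t+s'} \ge (s'/N)\,\omega_{t+s'}$ and the $\omega_t$ increase,
\[
 1 - \theta(s) - \theta(s') = \frac{\sum_{t \le s} (\omega_{t+s'} - \omega_t)}{\sum_{t \le a} \omega_t} \ge \frac{s'}{N} \cdot \frac{s}{a} \ge \frac{2a}{9n},
\]
where the last step uses $a \ge 2$. Thus $D(W) \le (9n/a)\log(1/\epsilon)$. By~\eqref{eq:support}, this contradicts the hypothesis.
\end{proof}

\section{Lower bounds} \label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. Terms $o(1)$ refer to $n \to \infty$, with all other parameters fixed.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
This is the usual threshold example. For $t > 0$, let $f_1 = f_2$ be the indicator of
\[
 A = \bigl\{x : pn + t\sqrt{np(1-p)} \le |x| \le n/2\bigr\}.
\]
Then $\mu_p(A) \to \beta$, where $\beta = e^{-t^2/2 - O(\log t)}$ for large $t$ is the Gaussian tail probability. The two bits of $\mu$ have correlation $-\rho$, where $\rho = p/(1-p)$. By the central limit theorem applied to $|x^{(1)}| + |x^{(2)}|$, the error of $f$ is at most $e^{-t^2/(1-\rho)} + o(1)$.

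Let $g$ be a generalized polymorphism. Considering a random pair of disjoint $s$-sets shows that for each $s \le n/2$, the averages of $g_1$ and $g_2$ over layer $s$ sum to at most $1$. So some $g_j$ is at distance at least $\beta/2 - o(1)$ from $f_j$. Taking $\epsilon = \beta/3$ and $t \to \infty$ gives $C \ge 2/(1-\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
Let $P = \NAND_3 \cup \{(2,0,2),(0,2,2)\}$. For an odd $N$, let $s_j \in \mathbb{Z}_N$ be the number of $2$'s in $x^{(j)}$ modulo $N$. Then $s_1 + s_2 = s_3$ on $P^n$. By Behrend's construction~\cite{Behrend}, there is a set $T \subseteq \mathbb{Z}_N$ of density $\beta \ge e^{-O(\sqrt{\log N})}$ in which $a + b = 2c$ implies $a = b = c$. Let $f_1,f_2,f_3$ be the $\{0,1\}$-valued indicators of $s_1 \in T$, $s_2 \in T$, and $s_3 \in \{2c : c \in T\}$.

The output leaves $P$ exactly on the event $\mathcal{E}$ that $s_1 = s_2 \in T$. The law of $(s_1,s_2)$ tends to the uniform distribution, and so $\Pr[\mathcal{E}] = \beta/N + o(1)$. Moreover, $\Pr[\mathcal{E} \mid x^{(j)}] \le 1/N + o(1)$ outside a set of $x^{(j)}$ of measure $o(1)$. Indeed, given a typical $x^{(1)}$, the residue $s_2$ is that of a binomial variable with $\Omega(n)$ trials, and so it is asymptotically uniform. The same is true of $s_1$ given a typical $x^{(2)}$ or $x^{(3)}$. In each case, $\mathcal{E}$ allows at most one value of this residue.

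If $g$ is a generalized polymorphism, then whenever $\mathcal{E}$ occurs, some $g_j$ differs from $f_j$. Hence
\[
 \frac{\beta}{N} \le \frac{1}{N}\sum_{j=1}^3 \Pr[g_j \neq f_j] + o(1).
\]
So for large $n$, the tuple $f$ has error at most $2/N$, and is not $(\beta/4)$-close to any generalized polymorphism. Given a small $\epsilon$, we can arrange that $\beta \ge 4\epsilon$ with $N = e^{\Omega(\log^2(1/\epsilon))}$.
\end{proof}

\section{General alphabets} \label{sec:alphabet}

In this section we prove Theorem~\ref{thm:alphabet}. Fix $P$ and $\mu$ as in the theorem. Only the values of $f_j$ on $\Sigma_j^n$ matter. Degrees, influences, the noise operator $T_\rho$, and $\Stab_\rho[h] = \langle h, T_\rho h\rangle$ are defined using the Efron--Stein decomposition for the relevant marginal. A function $h$ is \emph{$(d,\tau)$-regular} if all influences of $h^{\le d}$ are at most $\tau$. We use four known results.
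\begin{enumerate}[(T1)]
\item \emph{Inverse theorem}~\cite[Theorem 1]{BKLM}. For every $\zeta > 0$ there is $\xi > 0$ such that if $h_j\colon \Sigma_j^n \to [-1,1]$ satisfy $|\Ex_{\mu^n} \prod_j h_j| \ge \zeta$, then $\Stab_{1-\xi}[h_j] \ge \xi$ for all $j$. This is stated there for large $n$, which we can ensure by adding dummy coordinates.
\item \emph{Invariance principle}~\cite{Mossel10,IM}. For all $d$, all $\zeta > 0$, and every Lipschitz $\Psi\colon \mathbb{R}^m \to \mathbb{R}$, there is $\tau > 0$ with the following property. Let $Q_1,\dots,Q_m\colon P^n \to \mathbb{R}$ have degree at most $d$, norm at most $1$, and influences at most $\tau$. Write them as multilinear polynomials in an orthonormal basis of the mean-zero functions of each row. Then replacing the basis functions by independent standard Gaussians changes $\Ex \Psi(Q_1,\dots,Q_m)$ by at most $\zeta$.
\item \emph{Gaussian reverse H\"older inequality}~\cite[Theorem 1]{CDP}. Let $G_1,\dots,G_m$ be jointly Gaussian vectors, each of them standard, whose joint covariance matrix is at least $\lambda I$, where $\lambda > 0$. Then $\Ex \prod_j h_j(G_j) \ge \prod_j (\Ex h_j(G_j)^\lambda)^{1/\lambda}$ for all measurable $h_j \ge 0$.
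\item \emph{Jones' regularity lemma}~\cite{Jones}, in the form of~\cite[Theorem 8.1]{AF}. Suppose that we are given $k$ functions $\Sigma_j^n \to [0,1]$, parameters $d,\tau,\zeta$, and a set $J \subseteq [n]$. Then there is $J' \supseteq J$, of size bounded in terms of $|J|,k,d,\tau,\zeta,\mu$, such that for each function, fixing the coordinates in $J'$ at random leaves a $(d,\tau)$-regular function with probability at least $1-\zeta$.
\end{enumerate}

\subsection{Counting lemma}

\begin{lemma}[Counting lemma] \label{lem:alphabet-counting}
For every $\theta > 0$ there are $d$ and $\tau,\gamma > 0$ such that the following holds for all $n$. If $h_j\colon \Sigma_j^n \to \{0,1\}$ are $(d,\tau)$-regular and $\Ex h_j \ge \theta$ for all $j$, then $\Ex_{\mu^n} \prod_j h_j \ge \gamma$.
\end{lemma}
\begin{proof}
For each $j$, choose an orthonormal basis of the mean-zero functions on $\Sigma_j$. Since $P$ has no embedding into $\mathbb{R}$, the union of these bases is linearly independent as a set of functions on $P$. So its covariance matrix is at least $\lambda I$, for some $\lambda \in (0,1]$ depending only on $\mu$.

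Let $\zeta > 0$ be small in terms of $\theta$ and $\lambda$, and take $\xi$ from (T1). For small $\beta > 0$,
\[
 \Stab_{1-\xi}[h_j - T_{1-\beta}h_j] \le \max_k (1-\xi)^k(\beta k)^2 < \xi.
\]
So replacing the $h_j$ by $T_{1-\beta}h_j$, one at a time, changes the expectation of the product by at most $m\zeta$.

Choose $d$ with $(1-\beta)^d \le \zeta$. Then $Q_j = (T_{1-\beta}h_j)^{\le d}$ is within $\zeta$ of $T_{1-\beta}h_j$ in $L^2$, and its influences are at most $\tau$. Let $\phi$ denote truncation to $[0,1]$. Choose $\tau$ using (T2), for the functions $\prod_j \phi(t_j)$ and $\phi(t_1),\dots,\phi(t_m)$. The Gaussian version of $Q_j$ is a function of a standard Gaussian vector $G_j$, and the joint covariance of the $G_j$ is at least $\lambda I$. Also $\Ex \phi(Q_j(G_j)) \ge \theta - 2\zeta$. Since $\phi^\lambda \ge \phi$, (T3) gives
\[
 \Ex_{\mu^n} \prod_j h_j \ge \Ex \prod_j \phi(Q_j(G_j)) - (2m+1)\zeta \ge (\theta-2\zeta)^{m/\lambda} - (2m+1)\zeta.
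\]
The right-hand side is positive for small $\zeta$.
\end{proof}

\subsection{Main result}

We use two levels of regularity, as in the induced graph removal lemma~\cite{AFKS}.

\begin{proof}[Proof of Theorem~\ref{thm:alphabet}]
Assume that $\epsilon \le 1$. Let $\theta = \epsilon/(2|\Sigma|)$ and $\kappa = \epsilon^2/(16|\Sigma|)$, and take $d,\tau,\gamma$ from Lemma~\ref{lem:alphabet-counting}. Let $h_{j,\sigma}$ be the indicator of $f_j = \sigma$. Starting from $J_0 = \emptyset$, obtain $J_{t+1} \supseteq J_t$ by applying (T4) to these functions with $\zeta = \min(\mu)^{|J_t|}/(4m|\Sigma|)$.

The energy $\sum_{j,\sigma} \|\Ex[h_{j,\sigma} \mid x_{J_t}]\|_2^2$ is non-decreasing in $t$, and lies in $[0,m]$. So for some $t \le m/\kappa$, it increases by at most $\kappa$ between $J = J_t$ and $J' = J_{t+1}$. The size of $J'$ is bounded in terms of $\epsilon$, $\mu$ and $|\Sigma|$.

Sample the rows in $J' \setminus J$ according to $\mu$, and call the result $z$. For $y \in \Sigma_j^J$, let $u_{j,\sigma}(y)$ be the mean of $h_{j,\sigma}$ given that its input equals $y$ on $J$. Let $v_{j,\sigma}(y)$ be its mean given also that the input equals $z^{(j)}$ on $J' \setminus J$. By the choice of $\zeta$ and by Markov's inequality, each of the following fails with probability at most $1/4$:
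\begin{enumerate}[(i)]
\item for all $j,\sigma,y$, the subfunction of $h_{j,\sigma}$ given by $y$ and $z^{(j)}$ is $(d,\tau)$-regular;
\item $\Pr[f(x) \notin P \mid z] \le 4\delta$;
\item $\sum_{j,\sigma} \|u_{j,\sigma} - v_{j,\sigma}\|_2^2 \le 4\kappa$.
\end{enumerate}
Fix $z$ satisfying all three.

Call $\sigma$ \emph{popular} for $(j,y)$ if $v_{j,\sigma}(y) \ge \theta$. Some symbol is always popular. On an input which equals $y$ on $J$, let $g_j$ agree with $f_j$ if the value of $f_j$ is popular for $(j,y)$, and let it take some popular value otherwise. By~(iii),
\[
 \Pr[g_j \neq f_j] \le |\Sigma|\theta + \sum_\sigma \|u_{j,\sigma} - v_{j,\sigma}\|_1 \le \epsilon/2 + \sqrt{4\kappa|\Sigma|} = \epsilon.
\]

Suppose that $g(x) = w \notin P$ for some $x \in P^n$. Each $w_j$ is popular for $(j,x^{(j)}|_J)$. By~(i) and Lemma~\ref{lem:alphabet-counting}, given $z$ and the rows of $x$ in $J$, the tuple $f$ outputs $w$ with probability at least $\gamma$. By~(ii), $4\delta \ge \min(\mu)^{|J|}\gamma$, which is false for small enough $\delta$.
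\end{proof}

\section{Open questions} \label{sec:open}

\begin{enumerate}
\item Does the conclusion of Theorem~\ref{thm:alphabet} hold for predicates which have Abelian embeddings? This is what remains of the conjecture of Alekseev and Filmus. The question is closely related to the same-set hitting problem of H\k{a}z{\l}a, Holenstein and Mossel~\cite{HHM}.

\item Which predicates over larger alphabets admit a polynomial bound? The predicate in Theorem~\ref{thm:lower}(b) embeds into $\mathbb{Z}$. We do not know whether a polynomial bound holds for all flexible predicates.

\item What is the best exponent in Theorem~\ref{thm:main} for a given $P$ and $\mu$? Our proof does not determine it, even for $\NAND_2$.
\end{enumerate}

\begin{thebibliography}{99}
\small
\bibitem{AF} Y. Alekseev and Y. Filmus. Approximate polymorphisms of predicates. arXiv:2506.12155, 2025.
\bibitem{AFKS} N. Alon, E. Fischer, M. Krivelevich, and M. Szegedy. Efficient testing of large graphs. \emph{Combinatorica} 20, 2000.
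\bibitem{Behrend} F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA} 32, 1946.
\bibitem{BKLM} A. Bhangale, S. Khot, Y. P. Liu, and D. Minzer. On approximability of satisfiable $k$-CSPs: VII. arXiv:2411.15136, 2024.
\bibitem{BLR} M. Blum, M. Luby, and R. Rubinfeld. Self-testing/correcting with applications to numerical problems. \emph{J. Comput. System Sci.} 47, 1993.
\bibitem{Bollobas} B. Bollob\'as. On generalized graphs. \emph{Acta Math. Acad. Sci. Hungar.} 16, 1965.
\bibitem{CFMMS} G. Chase, Y. Filmus, D. Minzer, E. Mossel, and N. Saurabh. Approximate polymorphisms. \emph{STOC}, 2022.
\bibitem{CDP} W.-K. Chen, N. Dafnis, and G. Paouris. Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.} 280, 2015.
\bibitem{DT} S. Das and T. Tran. Removal and stability for Erd\H{o}s--Ko--Rado. \emph{SIAM J. Discrete Math.} 30, 2016.
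\bibitem{DP} M. Davis and H. Putnam. A computing procedure for quantification theory. \emph{J. ACM} 7, 1960.
\bibitem{DH} E. Dokow and R. Holzman. Aggregation of binary evaluations. \emph{J. Econom. Theory} 145, 2010.
\bibitem{Filmus} Y. Filmus. Classification aggregation: a quantitative impossibility theorem. arXiv:2605.17136, 2026.
\bibitem{FLMM} Y. Filmus, N. Lifshitz, D. Minzer, and E. Mossel. AND testing and robust judgement aggregation. \emph{STOC}, 2020.
\bibitem{Fox} J. Fox. A new proof of the graph removal lemma. \emph{Ann. of Math.} 174, 2011.
\bibitem{FR} E. Friedgut and O. Regev. Kneser graphs are like Swiss cheese. \emph{Discrete Analysis} 2018:2.
\bibitem{HHM} J. H\k{a}z{\l}a, T. Holenstein, and E. Mossel. Product space models of correlation: between noise stability and additive combinatorics. \emph{Discrete Analysis}, 2018.
\bibitem{IM} M. Isaksson and E. Mossel. Maximally stable Gaussian partitions with discrete applications. \emph{Israel J. Math.} 189, 2012.
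\bibitem{Jones} C. Jones. A noisy-influence regularity lemma for Boolean functions. arXiv:1610.06950, 2016.
\bibitem{Kalai} G. Kalai. A Fourier-theoretic perspective on the Condorcet paradox and Arrow's theorem. \emph{Adv. in Appl. Math.} 29, 2002.
\bibitem{Keller} N. Keller. A tight quantitative version of Arrow's impossibility theorem. \emph{J. Eur. Math. Soc.} 14, 2012.
\bibitem{LCCV} J. Liu, T. A. Courtade, P. Cuff, and S. Verd\'u. Information-theoretic perspectives on Brascamp--Lieb inequality and its reverse. arXiv:1702.06260, 2017.
\bibitem{MT} M. Madiman and P. Tetali. Information inequalities for joint distributions, with interpretations and applications. \emph{IEEE Trans. Inform. Theory} 56, 2010.
\bibitem{Mossel10} E. Mossel. Gaussian bounds for noise correlation of functions. \emph{Geom. Funct. Anal.} 19, 2010.
\bibitem{Mossel12} E. Mossel. A quantitative Arrow theorem. \emph{Probab. Theory Related Fields} 154, 2012.
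\bibitem{MOS} E. Mossel, K. Oleszkiewicz, and A. Sen. On reverse hypercontractivity. \emph{Geom. Funct. Anal.} 23, 2013.
\bibitem{NP} K. Nehring and C. Puppe. Abstract Arrowian aggregation. \emph{J. Econom. Theory} 145, 2010.
\bibitem{RS} I. Z. Ruzsa and E. Szemer\'edi. Triple systems with no six points carrying three triangles. \emph{Colloq. Math. Soc. J\'anos Bolyai} 18, 1978.
\bibitem{Szegedy} B. Szegedy. An information theoretic approach to Sidorenko's conjecture. arXiv:1406.6738, 2014.
\end{thebibliography}

\end{document}
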